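\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\arsinh}{\operatorname{arsinh}}

\begin{document}

\begin{center}
{\large\bf The three dimensional sausage and its ancient deformations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\begin{center}{\bf Abstract}\end{center}
Fateev's three dimensional sausage is an ancient solution of first-order RG flow (Ricci flow) on $S^3$ with $U(1)\times U(1)$ symmetry. We find all ancient solutions with this symmetry whose orbits stay bounded in the UV. There is exactly one for each flat invariant metric on the two-torus. Fateev's solutions form a two-parameter subfamily of this three-parameter family, and the others are new. We also prove that the new solutions with a diagonal metric approach the round sphere at exactly the slow rate seen in Suneeta's linearized analysis. The instability of the sausage therefore holds for the nonlinear flow, and it is realized by ancient solutions arbitrarily close to the sausage.

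\section{Introduction}

The coupling of a two dimensional nonlinear sigma model is the metric on its target space. To first order in $\alpha'$, its renormalization group (RG) flow is the Ricci flow
\begin{equation}
\partial_t g=-2\Ric(g).
\end{equation}
A solution defined for all sufficiently negative $t$ is called \emph{ancient}. Such a trajectory can be followed all the way into the ultraviolet (UV), and one would like to know how many there are on a given target space. On $S^2$ there are only two \cite{dhs}: the round sphere, and the sausage of Fateev, Onofri and Zamolodchikov \cite{foz}. In the UV the sausage looks like two cigars (Euclidean Witten black holes) joined together.

On $S^3$, the noncollapsed ancient solutions have been classified by Brendle, Daskalopoulos and Sesum \cite{bds}. They are the round sphere and Perelman's solution \cite{perelman}. Much less is known about collapsed solutions. Fateev \cite{fateev} found an explicit two-parameter family with $U(1)\times U(1)$ symmetry, whose sigma models are integrable \cite{lukyanov}. Bakas, Kong and Ni \cite{bkn} studied this family and its homogeneous limits, and asked for a classification of three dimensional ancient solutions of cohomogeneity one. Bourni, Buttsworth, Lafuente and Langford \cite{bbll} later constructed one more solution, a `pancake', in which one of the two circles becomes infinitely long in the UV. To our knowledge these are all the known collapsed examples, and no uniqueness theorem has been proved for Fateev's solutions.

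The stability of the three dimensional sausage was studied by Suneeta \cite{suneeta}. In the infrared (IR) the sausage approaches a round sphere of squared radius $\tau\to0$, with corrections of order $\tau^3$. Linearizing the flow, and keeping the leading term of the background, she found perturbations of order $\tau^2$. In this sense the sausage is unstable. She asked whether there are new ancient solutions with the continuous symmetries of the sausage, and whether another ancient solution could account for a slow mode.

We answer both questions in the affirmative, for the nonlinear flow. Let $U(1)\times U(1)$ act on $S^3\subset\mathbb C^2$ in the standard way, with angles $\chi_1,\chi_2$ of period $2\pi$. The generator $X_i=\partial/\partial\chi_i$ vanishes on a circle $\Gamma_i$. For an invariant metric put $G_{ij}=g(X_i,X_j)$. We say that an ancient invariant solution has \emph{bounded orbits} if $G_{ij}$ stays uniformly bounded as $t\to-\infty$. Our results are the following.

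\medskip\noindent
{\bf (A)} \emph{For every positive definite symmetric $2\times2$ matrix $Q$ there is an ancient invariant solution $g_Q$ on $S^3$ with bounded orbits, such that $G\to Q$ on each two dimensional orbit as $t\to-\infty$. It has positive sectional curvature and depends continuously on $Q$. Its UV limit at $\Gamma_i$ is a quotient of (cigar)$\,\times\,\mathbb R$, where the cigar has asymptotic radius $r_i=\sqrt{Q_{ii}}$.}

\medskip\noindent
{\bf (B)} \emph{Every ancient invariant solution on $S^3$ with bounded orbits equals $g_Q$ for exactly one $Q$, up to a translation of $t$ and an equivariant diffeomorphism. Fateev's solutions are exactly those with $r_1=r_2$.}

\medskip\noindent
{\bf (C)} \emph{Let $Q$ be diagonal with $r_1\ne r_2$. Translate $t$ so that $g_Q$ shrinks to a point at $t=0$, and put $\tau=-4t$. Let $\Pi=K_{\max}/K_{\min}-1$, where $K_{\max}$ and $K_{\min}$ are the extreme sectional curvatures on $S^3$. Then $C^{-1}\tau\le\Pi\le C\tau$ for small $\tau$ and some $C>0$. For the sausage, $\Pi=O(\tau^2)$.}

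\medskip
The quantity $\Pi$ is gauge invariant, and a correction of order $\tau^m$ to the round metric gives $\Pi=O(\tau^{m-1})$. Thus (C) is the $\tau^2$ rate of \cite{suneeta}, in a form that no choice of coordinates can remove.

Our main tool is an estimate of Anderson and Chow \cite{ac}, which has been used in other uniqueness problems by Brendle \cite{brendle} and by Bamler and Kleiner \cite{bk}. Ancient solutions are obtained as limits of long-lived ones in \cite{perelman,bbll} as well. The idea of looking for preserved inequalities on derivatives of the curvature also appears in \cite{bbll}, although the inequalities we need are different.

The paper is organized as follows. Section 2 describes the sausage and a model for the new geometries. In section 3 we estimate perturbations of the flow and construct the solutions. In section 4 we determine the UV behaviour of any solution with bounded orbits, which completes (A) and (B). Section 5 proves (C). We end with a Discussion, and derive the evolution equations in the Appendix.

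\section{The sausage geometry and its generalization}

Using the geodesics normal to the orbits as coordinate lines, any invariant metric can be written as
\begin{equation}\label{form}
g=ds^2+G_{ij}(s)\,d\chi_i\,d\chi_j,\qquad 0\le s\le L .
\end{equation}
Here $s$ is the distance from $\Gamma_1$, and $\bar s=L-s$ is the distance from $\Gamma_2$. The map $\chi\to-\chi$ is an isometry. Hence $\Ric(\partial_s,X_i)=0$, and the flow preserves the form (\ref{form}). We label orbits by the Hopf angle $\theta$, and $\partial_t$ is taken at fixed $\theta$ unless we say otherwise.

The decoupled perturbations $h_{\theta\chi_i}(\theta,t)$ of \cite{suneeta} are the Lie derivatives of $g$ along $f^j(\theta,t)X_j$, where $G_{ij}\partial_\theta f^j=h_{\theta\chi_i}$. They are therefore pure gauge, and new solutions must be sought within (\ref{form}).

With $\xi=\nu\tau$ and $\tau=-4t$, the sausage is
\begin{equation}\label{sausage}
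g=\frac{\sinh\xi}{\nu}\left[\frac{\cosh\xi\,d\theta^2}{W_1W_2}+\frac{\cos^2\theta\,d\chi_1^2}{W_1}+\frac{\sin^2\theta\,d\chi_2^2}{W_2}\right],
\end{equation}
where $W_1=\sin^2\theta+\cos^2\theta\cosh\xi$ and $W_2=\cos^2\theta+\sin^2\theta\cosh\xi$. As $\tau\to0$, $g/\tau$ is round up to smooth terms of order $\tau^2$, so $\Pi=O(\tau^2)$. Fateev's full family has a second parameter $\kappa\in(-1,1)$. Letting $\xi\to\infty$ in the formulae of \cite[section 3]{bkn}, where $\kappa$ is called $k$, gives
\begin{equation}\label{fateevQ}
G\longrightarrow\frac1\nu\begin{pmatrix}1&-\kappa\\-\kappa&1\end{pmatrix}
\end{equation}
on each two dimensional orbit. Since $\Ric>0$, $G$ increases to this limit, so the orbits are bounded. The matrices (\ref{fateevQ}) are exactly the positive definite ones with $Q_{11}=Q_{22}$.

Now let $Q$ be arbitrary. Define
\[
c_i=\frac{2}{r_i},\quad (P_i)_{jl}=\frac{Q_{ij}Q_{il}}{Q_{ii}},\quad E_1=e^{-c_1s},\quad E_2=e^{-c_2\bar s},\quad E=E_1+E_2 .
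\]
The metric (\ref{form}) on $s\ge0$ with
\begin{equation}\label{cigar}
G=Q-\sech^2(s/r_1)\,P_1
\end{equation}
is a quotient of (cigar)$\,\times\,\mathbb R$ by a screw motion. Its scalar curvature is $R=c_1^2\sech^2(s/r_1)$. It solves the flow when its points move by $\partial_ts=-c_1\tanh(s/r_1)$.

Our model superposes two such metrics. Let $\zeta$ be a smooth cutoff, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For large $L$, let $\hat g_L$ be the smooth metric on $S^3$ with
\begin{equation}\label{model}
G=Q-\zeta(\bar s)\sech^2(s/r_1)\,P_1-\zeta(s)\sech^2(\bar s/r_2)\,P_2 .
\end{equation}
We obtain a family $\hat g(t)$ on a fixed $S^3$ by setting $L=-(c_1+c_2)t$ and moving the points by
\[
\partial_ts=-c_1+\zeta(\bar s)\,c_1\big(1-\tanh(s/r_1)\big)-\zeta(s)\,c_2\big(1-\tanh(\bar s/r_2)\big).
\]
Let us show that, for very negative $t$,
\begin{equation}\label{error}
C^{-1}E\le R(\hat g)\le CE,\qquad |\partial_t\hat g+2\Ric(\hat g)|\le Ce^{c_1c_2t}R(\hat g).
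\end{equation}
Here and below, $C$ and $\delta$ denote positive constants which may change from line to line.

Where $s\le1$ or $\bar s\le1$, $\hat g$ is an exact cigar solution. Where $s,\bar s\ge2$, use the coordinate $x=s+c_1t=-\bar s-c_2t$. The pair $(G-Q,\partial_tx)$ is then the sum of the corresponding pairs for the two cigars, which are $O(E_1)$ and $O(E_2)$ with all derivatives. Both $R$ and $\partial_tg+2\Ric$ are smooth functions of this pair and its derivatives, and vanish when it does. So each equals the sum of its values on the two cigars, up to $O(E_1E_2)$. The same bound holds in the cutoff regions, where one $E_i$ is of order one. Since $\min(E_1,E_2)\le e^{c_1c_2t}$, we get (\ref{error}).

We will use the following standard facts.
\begin{itemize}
\item An ancient solution on $S^3$ has positive sectional curvature \cite{chen,h86} and $\partial_tR\ge0$ \cite{h93}. Its curvature is therefore bounded on $(-\infty,T]$ for each $T$ before extinction, and so are all derivatives of the curvature \cite{shi}.
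\item On $S^3$, positive sectional curvature is preserved. The solution shrinks to a point, and the normalized flow converges exponentially in every $C^m$ to a round metric \cite{h82,h86}.
\item A flow on a closed three-manifold which starts with $|\Rm|\le\Lambda$ exists with $|\Rm|\le2\Lambda$ for a time $t_\Lambda$ depending only on $\Lambda$. It continues as long as its curvature is bounded.
\end{itemize}

\section{Perturbing the flow}

Consider a smooth family of flows $g_\sigma(t)$ of the form (\ref{form}), where $\sigma_0\le\sigma\le\sigma_1$ and $t_\sigma\le t\le T$. Suppose that $R>0$ and $|\Rm|\le4\Lambda$ throughout, and that
\[
|\partial_\sigma g_\sigma|\le\epsilon(\sigma)R\quad\text{at }t=t_\sigma .
\]
Put $\epsilon=\int\epsilon(\sigma)d\sigma$. We claim that there is a reparametrization $\Phi$ of $\theta$ such that
\begin{equation}\label{lip}
e^{-C\epsilon}g_{\sigma_0}(T)\le\Phi^*g_{\sigma_1}(T)\le e^{C\epsilon}g_{\sigma_0}(T).
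\end{equation}
If $T-t_\sigma\ge t_\Lambda$ for all $\sigma$, we claim also that
\begin{equation}\label{curv}
\Big|\max|\Rm(g_{\sigma_1}(T))|-\max|\Rm(g_{\sigma_0}(T))|\Big|\le C\epsilon .
\end{equation}
The constant $C$ depends only on $\Lambda$, and not on the length of the time interval.

To see this, put $h=\partial_\sigma g+\mathcal L_Yg$, where the vector field $Y$ solves the linear parabolic equation
\[
\partial_tY=\operatorname{div}h-\tfrac12\nabla\tr h,\qquad Y(t_\sigma)=0 .
\]
By symmetry $Y$ is invariant and parallel to $\partial_\theta$. This is the DeTurck gauge, in which $h$ obeys the Lichnerowicz heat equation. For solutions of that equation on a three dimensional Ricci flow with $R>0$, Anderson and Chow \cite{ac} proved
\[
(\partial_t-\Delta)\frac{|h|^2}{R^2}\le\frac2R\,\nabla R\cdot\nabla\frac{|h|^2}{R^2}.
\]
Hence $|h|\le\epsilon(\sigma)R\le C\epsilon(\sigma)$ up to time $T$. Let $\Phi_\sigma$ be the diffeomorphisms generated, as $\sigma$ varies, by $Y(T)$. Then $\partial_\sigma(\Phi_\sigma^*g_\sigma(T))=\Phi_\sigma^*h$, which gives (\ref{lip}). Interior derivative estimates on $[T-t_\Lambda,T]$ give $|\nabla^2h|\le C\epsilon(\sigma)$ at time $T$. This bounds the $\sigma$-derivative of the curvature, and (\ref{curv}) follows.

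\paragraph{Construction of the solutions.}
Let $\Lambda$ bound the curvature of $\hat g$, and fix a very negative $T$. For $\sigma\le T$, let $g_\sigma(t)$ be the flow with $g_\sigma(\sigma)=\hat g(\sigma)$. At $t=\sigma$ we have $\partial_\sigma g_\sigma=\partial_t\hat g+2\Ric(\hat g)$. By (\ref{error}) we may take $\epsilon(\sigma)=Ce^{c_1c_2\sigma}$.

Fix $\sigma_0$, and suppose that the flows with $\sigma_0\le\sigma\le t$ have $|\Rm|\le4\Lambda$ up to some time $t\le T$. Those with $\sigma\ge t-t_\Lambda$ have $|\Rm|\le2\Lambda$. By (\ref{curv}), the others have $|\Rm|\le2\Lambda+Ce^{c_1c_2T}\le3\Lambda$ at time $t$. So the bound $4\Lambda$ is never reached, and all the flows exist up to $T$. By (\ref{lip}), after a reparametrization of $\theta$ at each time,
\begin{equation}\label{close}
(1-Ce^{c_1c_2t})\,\hat g(t)\le g_\sigma(t)\le(1+Ce^{c_1c_2t})\,\hat g(t),\qquad\sigma\le t\le T .
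\end{equation}

In particular, the diameter and the lengths of $X_1,X_2$ at time $T$ are bounded above, and the volume is bounded below. Apply Hamilton's compactness theorem \cite{h95} to the flows together with their Killing fields. As $\sigma\to-\infty$, a subsequence converges smoothly to an ancient invariant solution on $S^3$, which we call $g_Q$. By (\ref{close}) it has bounded orbits, and as $t\to-\infty$,
\begin{equation}\label{normal}
G|_{s=L/2}\to Q,\qquad L(t)+(c_1+c_2)t\to0 .
\end{equation}

\paragraph{A convergence criterion.}
Call a sequence of metrics $\gamma_j$ of the form (\ref{form}) \emph{asymptotic to the model} if their lengths $L_j$ tend to infinity and, identifying points by $(s,\chi_1,\chi_2)$,
\begin{equation}\label{asym}
\sup_{S^3}\;E^{-1}\sum_{m=0}^2|\nabla^m(\gamma_j-\hat g_{L_j})|\longrightarrow0 .
\end{equation}
Norms and derivatives here are those of $\hat g_{L_j}$. Suppose that $\gamma_j$ is such a sequence, and that $g(t)$ is an ancient solution which is asymptotic to the same model as $t\to-\infty$. Define $t_j$ by $L(t_j)=L_j$, and let $\gamma_j(t)$ be the flow with $\gamma_j(t_j)=\gamma_j$. Then the following holds.

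\medskip\noindent
$(*)$ \emph{For each fixed $T$ before the extinction of $g$, the flow $\gamma_j(t)$ exists up to $T$ for large $j$. The length $L$ and the matrix $G(s)$ of $\gamma_j(T)$ converge to those of $g(T)$, smoothly on compact subsets of $0<s<L$.}

\medskip
Indeed, start flows at time $t_j$ from $(1-\sigma)g(t_j)+\sigma\gamma_j$, $0\le\sigma\le1$. By (\ref{error}) and (\ref{asym}) these metrics have $R\ge C^{-1}E$, and $\epsilon\to0$ as $j\to\infty$. Let $\Lambda$ bound their curvature, and that of $g$ up to time $T$. The flows have $|\Rm|\le2\Lambda$ until $t_j+t_\Lambda$. Afterwards, (\ref{curv}) improves the bound $4\Lambda$ to $\Lambda+C\epsilon$. So they exist up to $T$, and (\ref{lip}) gives convergence of $L$ and $G(s)$. The convergence is smooth because the derivatives of the curvature are bounded.

\section{The UV limit of solutions with bounded orbits}

Let $g(t)$ be any ancient invariant solution with $|X_1|,|X_2|\le r$. We will show that it is asymptotic to the model for some $Q$. This requires care, because $E$ is exponentially small in the middle of the sausage. Throughout, $t$ is very negative. We use the notation
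\[
S=\tfrac12G^{-1}G_s,\quad H=\tr S,\quad N=\tr S^2,\quad\rho=\sqrt{\det G},\quad\Box=\partial_t-\Delta .
\]
Subscripts $s$ and $x$ denote derivatives. We have $\partial_ts=-V$, where $V=\int_0^s\Ric(\partial_s,\partial_s)\,ds$. The matrix $S$ is the shape operator of the orbits. Since the curvature is positive, $S_s+S^2\le0$, and so
\begin{equation}\label{riccati}
-1/\bar s\le S\le1/s .
\end{equation}

\paragraph{A comparison principle.}
Along a normal geodesic $X_1$ is a Jacobi field. Thus $\varphi=|X_1|$ satisfies $\varphi_{ss}\ge-r\Ric(\partial_s,\partial_s)$, and $\varphi_s\ge1-rV$. As $\varphi_s(L)=0$, we get $-\partial_tL=V(L)\ge1/r$, so $L\to\infty$. Also $\varphi_s\le1/2$ somewhere in $[0,2r]$, so $V\ge1/(2r)$ for $s\ge2r$. The same holds from the other end.

Call the region $s,\bar s\ge8r$ the \emph{neck}. The curvature is bounded, and $\Ric(\partial_s,\partial_s)\le-H_s$ with $H$ bounded on the neck. So $V(L)\le C$ and $L\le C|t|$. On the neck $-\Box s=V+H\ge1/(4r)$, and likewise for $\bar s$. For $0<k\le1/(8r)$ it follows that
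\begin{equation}\label{eta}
\eta=e^{-ks}+e^{-k\bar s}\quad\text{satisfies}\quad\Box\eta\ge k^2\eta .
\end{equation}

Consider a part of the neck given by $s\ge D_1(t)$, $\bar s\ge D_2(t)$, $t\le T$, with $D_1,D_2$ continuous and bounded. \emph{Suppose that $u\le C/\min(s,\bar s)$ there, that $\Box u\le0$ wherever $u>0$, and that $u\le0$ on the two boundary tori. Then $u\le0$.} For given $\epsilon>0$ we have $u\le\epsilon+C_\epsilon\eta$ at every time $t_0$. The maximum principle and (\ref{eta}) give $u\le\epsilon+C_\epsilon e^{-k^2(t-t_0)}\eta$ for $t\ge t_0$. Now let $t_0\to-\infty$, and then $\epsilon\to0$.

\paragraph{The neck is exponentially flat.}
By (\ref{aN}), $\Box\sqrt N\le0$. Applying the comparison principle to $\sqrt N-C\eta$ gives $|S|\le C\eta$ on the neck. Since $S_{ss}$ is bounded there, interpolation gives $|S_s|\le C\eta^{1/2}$.

Fix an orbit $\theta_*$ which lies in the neck at some time, and let $\ell_i(t)$ be its distance from $\Gamma_i$. At earlier times $\partial_t\ell_i\le-1/(2r)$, so $\eta\le Ce^{\delta t}$ at $\theta_*$. As $t\to-\infty$, $G(\theta_*,t)$ increases to a positive definite limit $Q$. Since $\partial_tG=2G(S_s+HS)$, the error is $O(e^{\delta t})$.

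Put $x=s-\ell_1(t)$. Because $(V+H)_s=-N$, on functions of $(x,t)$ we have
\[
\Box=\partial_t|_x-\partial_x^2-w\,\partial_x,\qquad w=H|_{\theta_*}-\int_0^xN\,dx .
\]
Integrating from $\theta_*$ shows that $|G-Q|+|w|\le C(\eta+e^{\delta t})$. Since $L\le C|t|$, we can decrease $k$ so that $e^{\delta t}\le C\eta$ and $k\le c_*:=\min(c_1,c_2)$. Then
\begin{equation}\label{flat}
|G-Q|+|S|+|w|\le C\eta\quad\text{on the neck.}
\end{equation}

\paragraph{The two ends are cigars.}
The length of $\Gamma_1$ increases as $t$ decreases, and the normal exponential map of $\Gamma_1$ is injective up to distance $L$. So the injectivity radius at $\Gamma_1$ is bounded below. For any $t_j\to-\infty$, a subsequence of the flows $g(t+t_j)$ based on $\Gamma_1$ converges, together with $X_1$ and $X_2$. The limit is a complete eternal flow on $\mathbb R^2\times S^1$ with bounded nonnegative curvature. It is not flat, since $V\ge1/(2r)$ at $s=2r$.

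A complete noncompact manifold of positive sectional curvature is diffeomorphic to Euclidean space \cite{gm}. So the limit has a vanishing sectional curvature at every time. By the strong maximum principle \cite{h86}, its universal cover is a product flow $\Sigma\times\mathbb R$. The field $X_1$ is a rotation of the plane $\Sigma$ with bounded orbits, so $\Sigma$ has bounded width. A complete eternal flow on the plane with bounded curvature and bounded width is a cigar \cite{ds}.

The Killing fields $X_1,X_2$ are therefore combinations of the rotation of the cigar and the translation of $\mathbb R$. By (\ref{flat}), $G\to Q$ as $s\to\infty$ in the limit, and this forces $G$ to be (\ref{cigar}). The limit is thus independent of the sequence. Hence $g(t)$ converges smoothly to (\ref{cigar}) on every tube $s\le D$, and similarly at $\Gamma_2$.

It follows that $V\to c_1\tanh(s/r_1)$ on these tubes. So every fixed two dimensional orbit moves infinitely far from both circles, and $G\to Q$ on it by (\ref{flat}).

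\paragraph{The position of the ends.}
Let us show that there are constants $\ell_i^0$ with
\begin{equation}\label{ell}
\ell_i(t)=-c_it+\ell_i^0+o(1).
\end{equation}
We use the volume of the solid torus $\Omega=\{s\le\ell_1\}$. Enclosed area plays a similar role for mean curvature flow in \cite{blt}.

Choose $n\in\mathbb R^2$ with $Q_{1j}n^j=0$ and $Q_{ij}n^in^j=1$, so that $|n^2|=r_1/\sqrt{\det Q}$ for its second component. Put $X=n^iX_i$ and
\[
\vartheta=g(X,\cdot)-Q_{2j}n^j\,d\chi_2=(G-Q)_{ij}\,n^i\,d\chi_j .
\]
This one-form is smooth on $\Omega$. As $X$ is Killing, $g(X,\cdot)$ solves the Hodge heat equation. So does $d\chi_2$, which is closed, coclosed and independent of $t$. Hence $\Box|\vartheta|^2=-2|\nabla\vartheta|^2$.

The form $\vartheta$ vanishes for the metric (\ref{cigar}). Together with (\ref{flat}), this shows that $\sup_\Omega|\vartheta|\to0$ as $t\to-\infty$. On $\partial\Omega$ we have $|\vartheta|\le Ce^{\delta t}$. By the maximum principle, $|\vartheta|\le Ce^{\delta t}$ on all of $\Omega$. Now $\nabla X$ is a multiple of $d\vartheta$. Interior estimates, and (\ref{flat}) near $\partial\Omega$, give $|SX|\le Ce^{\delta t}$ on $\Omega$. Also $|X|^2=1+\vartheta(X)$. We conclude that
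\[
\rho_s(0)=|X_2|_{\Gamma_1}=\frac{\sqrt{\det Q}}{r_1}+O(e^{\delta t}),\qquad\rho\,|\det S|\le\rho\,|S|\,\frac{|SX|}{|X|}\le Ce^{\delta t}.
\]
In the last step, $\rho|S|$ is bounded by (\ref{riccati}) and $\rho\le r\min(s,r)$. Using (\ref{aR}) for the scalar curvature,
\begin{align*}
\frac{d}{dt}\int_0^{\ell_1}\rho\,ds=-\int_0^{\ell_1}R\rho\,ds&=2\rho_s(\ell_1)-2\rho_s(0)-2\int_0^{\ell_1}\rho\det S\,ds\\
&=-c_1\sqrt{\det Q}+O(e^{\delta t}).
\end{align*}
On the other hand, $\int_0^{\ell_1}(\rho-\sqrt{\det Q})\,ds$ has a finite limit, by (\ref{flat}) and the convergence to the cigar. This proves (\ref{ell}) for $i=1$, and the other end is the same.

\paragraph{Sharp behaviour in the neck.}
Put $z_1=x-c_1t+\ell_1^0$ and $z_2=-x-c_2t+\ell_2^0$. By (\ref{ell}), $z_1=s+o(1)$ and $z_2=\bar s+o(1)$. In this paragraph we define $E_i$ and $\eta$ with $z_1,z_2$ in place of $s,\bar s$. This changes them by factors $1+o(1)$.

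The operator $\partial_t|_x-\partial_x^2$ multiplies $e^{-\lambda_1z_1-\lambda_2z_2}$ by $\lambda_1c_1+\lambda_2c_2-(\lambda_1-\lambda_2)^2$. So it annihilates $E_1$ and $E_2$. Applied to
\[
F=(e^{-kz_2}-e^{-kz_1})(E_1-E_2),
\]
it gives at least $kc_*\eta E$. Note that $|F|+|F_x|\le C\eta E$. By (\ref{flat}), where $z_1$ and $z_2$ are both large,
\begin{equation}\label{F}
\Box F\ge\tfrac12kc_*\,\eta E,\qquad|\Box E_i|\le C\eta E .
\end{equation}
For a large constant $C_1$, the function $E+C_1F$ is therefore a supersolution. It is comparable to $E$ when $z_1,z_2$ are large enough. Comparing $\sqrt N$ with a multiple of it gives $|S|\le CE$.

Next put $U=G-Q+4E_1P_1+4E_2P_2$. By (\ref{aG}) and (\ref{F}), $|\Box U|\le C\eta E$. Fix a large $D$. The convergence to the cigars gives $|U|\le Ce^{-kD}E$ on the tori $z_i=D$ for $t\le T(D)$, with $C$ independent of $D$. Compare each component of $\pm U$ with
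\[
C_2F+C_3e^{-kD}E .
\]
Choose $C_2$ so that $C_2\Box F\ge|\Box U|+\eta E$. Then choose $C_3$ so that the barrier is positive and dominates $|U|$ on the boundary. For large $D$, the second term contributes less than $\eta E$ in absolute value to $\Box$ of the barrier. The comparison principle gives
\[
|U|\le Ce^{-kD}E\qquad\text{for }z_1,z_2\ge D,\quad t\le T(D).
\]

In particular $|G-Q|\le CE$. By (\ref{aG}), $G-Q$ solves a linear parabolic equation whose coefficient $w-G_xG^{-1}$ has bounded derivatives. So each $x$-derivative of $G-Q$, and hence of $U$, is $O(E)$. Interpolation gives $|U_x|+|U_{xx}|\le Ce^{-kD/3}E$ in the same region. Since $D$ is arbitrary and we have smooth convergence on the two tubes, \emph{$g(t)$ is asymptotic to the model} in the sense of (\ref{asym}).

\paragraph{Uniqueness.}
Let $g$ and $g'$ be two solutions with the same $Q$. By (\ref{ell}) we can translate time so that both satisfy (\ref{normal}). Apply $(*)$ to $\gamma_j=g'(t_j')$ with $t_j'\to-\infty$. Then $t'_j-t_j\to0$ and $\gamma_j(T)=g'(T+t'_j-t_j)$. So $g(T)$ and $g'(T)$ have the same $L$ and $G(s)$ for every early $T$. Matching arclength gives an isometry between them. It is independent of $T$, by forward uniqueness of the flow.

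The solution constructed in section 3 has limit $Q$ by (\ref{normal}). Together with (\ref{fateevQ}), this proves (B).

The constants in section 3 are locally uniform in $Q$. If $Q_j\to Q$, every subsequence of $g_{Q_j}$ therefore has a further subsequence converging smoothly, up to reparametrization, to a solution with bounded orbits that satisfies (\ref{normal}). By uniqueness this limit is $g_Q$. So $g_Q$ depends continuously on $Q$, smoothly on compact time intervals before extinction. This completes (A).

The solutions with $r_1\ne r_2$ differ from all those listed in the Introduction. Their nonflat UV limits are two solid tori with different maximal scalar curvatures $c_1^2$ and $c_2^2$. In Fateev's solutions the two are isometric, the nonflat limit of the pancake is simply connected, and the remaining examples are homogeneous or noncollapsed.

\section{A special class of deformations: the approach to the sphere}

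Let $Q$ be diagonal. The construction then preserves the reflection $\chi_1\to-\chi_1$, so $g_Q$ has the form
\[
g=ds^2+\varphi^2d\chi_1^2+\psi^2d\chi_2^2 .
\]
After exchanging the two angles if necessary, we may assume $c_1<c_2$.

For any diagonal flow with positive sectional curvature, define
\[
p=\varphi_s/\varphi,\qquad q=-\psi_s/\psi,\qquad\alpha=p_s/p,\qquad\beta=q_s/q .
\]
Then $H=p-q$ and $N=p^2+q^2$. The principal sectional curvatures are
\[
K_0=pq,\qquad K_1=-p(\alpha+p),\qquad K_2=q(\beta-q).
\]
So $p,q>0$. With $k_i=K_i/K_0$ we have
\begin{equation}\label{ab}
\alpha=-p-k_1q<0,\qquad\beta=q+k_2p>0 .
\end{equation}
The $K_i$ are smooth functions on $S^3$, with $k_2=1$ on $\Gamma_1$ and $k_1=1$ on $\Gamma_2$.

For the sausage (\ref{sausage}), $K_0=2\nu/\sinh2\xi$ is constant in space. This suggests measuring the departure from the sausage by
\begin{equation}\label{yab}
y=\alpha+\beta=(\log K_0)_s,\qquad a=p^2-q^2-\alpha_s,\qquad b=p^2-q^2+\beta_s .
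\end{equation}
Note that $y_s=b-a$. Put $u=a/q$ and $v=b/p$. Differentiating $K_1$ and $K_2$ gives
\begin{equation}\label{uv}
u=\frac{(K_1)_s}{K_0}+(k_1^2-1)q,\qquad v=\frac{(K_2)_s}{K_0}-(k_2^2-1)p .
\end{equation}
Hence $y$, $u$ and $v$ are each $\rho=\varphi\psi$ times a smooth function on $S^3$. We will also need
\begin{equation}\label{I}
I=\alpha^2-N=2K_1+(k_1^2-1)q^2,\qquad I_s=-2\alpha a-2q^2y .
\end{equation}

\paragraph{Three preserved inequalities.}
Let $\mathcal P=\Box-2y\,\partial_s$. In the Appendix we derive the exact system
\begin{equation}\label{system}
\mathcal P\begin{pmatrix}3y\\u\\v\end{pmatrix}=
\begin{pmatrix}
-3N-2y_s&-6\alpha q&6\beta p\\
2\beta q&N+2\alpha\beta-6q^2-2a&2pq\\
-2\alpha p&2pq&N+2\alpha\beta-6p^2+2b
\end{pmatrix}
\begin{pmatrix}3y\\u\\v\end{pmatrix}.
\end{equation}
By (\ref{ab}), all off-diagonal entries are positive. The three column sums are $-N+m_j$, where
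\begin{align}
m_0&=2(K_1+K_2)-2y_s,\nonumber\\
m_1&=(6-2k_1k_2)K_0+4(k_1-1)q^2-2(k_2-1)p^2-2a,\label{m}\\
m_2&=(6-2k_1k_2)K_0+4(k_2-1)p^2-2(k_1-1)q^2+2b .\nonumber
\end{align}
Although the matrix is singular on the two circles, the $m_j$ are smooth on $S^3$.

Let us show that the conditions
\begin{equation}\label{cone}
y\ge0,\qquad u\ge0,\qquad v\ge0
\end{equation}
are preserved. On a compact time interval, let $C$ bound the $m_j$. Let $Z_-\ge0$ be the sum of the negative parts of $3y,u,v$. It vanishes initially and on both circles. Suppose that $e^{-(C+1)t}Z_-$ has a positive maximum. Let $Z_0$ be minus the sum of those components which are negative at the maximum point. Then $Z_0$ is smooth and $Z_0\le Z_-$, with equality at that point. So $\mathcal PZ_0\ge(C+1)Z_0$ there. But the signs of the off-diagonal entries and the bound on the column sums give $\mathcal PZ_0\le CZ_0$ there, a contradiction.

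\paragraph{The solution $g_Q$ satisfies the inequalities.}
By $(*)$, it is enough to find positively curved metrics which satisfy (\ref{cone}) and are asymptotic to the model. We do this by prescribing $a$ and $b$.

Let $\omega\ge0$ be a smooth function supported in $(0,1)$, with integral $c_2-c_1$. For small $\epsilon$ put $M=\sqrt{\log(1/\epsilon)}$. Using an arclength coordinate $x$, set
\[
a=\omega(x-M),\qquad b=\omega(-x-M).
\]
Solve the last two equations of (\ref{yab}) as ordinary differential equations for $\log p$ and $\log q$, with
\[
p=q=\epsilon,\qquad\alpha=-c_1,\qquad\beta=c_2\qquad\text{at }x=0 .
\]
Since $y_x=b-a$, we have $y\ge0$ everywhere and $y=0$ for $|x|\ge M+1$. So (\ref{cone}) holds.

On $|x|\le M+1$, as long as $|\alpha|,|\beta|\le2c_2$ we have $p,q\le\sqrt\epsilon$. Thus $-\alpha$ and $\beta$ stay within $O(\epsilon M)$ of $[c_1,c_2]$ on this whole interval.

Consider now $x\le0$, where $a=0$. On the support of $y$ we have $q\le\epsilon e^{c_1x/2}$, so (\ref{I}) gives $I=c_1^2+O(\epsilon^2)$. Therefore $\alpha$ stays negative, $\beta=y-\alpha$ stays positive, $q\le\epsilon$, and
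\begin{equation}\label{alpha}
\alpha^2=c_1^2+p^2+O(\epsilon^2)\qquad(x\le0).
\end{equation}
So $p$ blows up at a finite negative $x$, which we take as $s=0$. Near that point $I$ and $K_0$ are constant, and $z=1/p$ solves
\[
z_s=(1+Iz^2+K_0^2z^4)^{1/2},\qquad z(0)=0 .
\]
Hence $z$ and $q=K_0z$ are smooth and odd in $s$. Normalizing $\varphi$ by $\varphi_s(0)=1$, the metric closes up smoothly on $\Gamma_1$. The same argument on $x\ge0$, with $\beta^2-N$ in place of $I$, closes it up on $\Gamma_2$.

The curvature is positive. Indeed $-\alpha>p$ by (\ref{alpha}) for $x\le0$, while $p\le\epsilon<c_1/2\le-\alpha$ for $x\ge0$. Similarly $\beta>q$. On $\Gamma_1$ we have $K_1=I/2>0$ and $K_2=K_0>0$, and likewise on $\Gamma_2$.

It remains to check (\ref{asym}). Integrate $ds=dp/(p\alpha)$ and $d\log\varphi=dp/\alpha$ using (\ref{alpha}). For $x\le0$ this gives
\[
c_1s=\big(1+O(\epsilon^2)\big)\arsinh(c_1/p),\qquad\log(r_1/\varphi)=\arsinh(p/c_1)+O(\epsilon^2).
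\]
Here $s\le C\log(1/\epsilon)$. In particular $E_1$, and likewise $E_2$, is comparable to $\epsilon$ at $x=0$. So $E\ge C^{-1}\epsilon$ everywhere. On $0\le x\le M$ we have $\alpha=-c_1+O(\epsilon M)$. Combining these facts, for $s\ge1$ and $x\le M$,
\[
p=\frac{c_1+o(1)}{\sinh c_1s},\qquad\alpha=-c_1\coth c_1s+o(1),\qquad\varphi=r_1\tanh(s/r_1)+o(E).
\]
For $x\ge M$, the bound $\alpha\le-c_1/2$ shows that $p$ and $\log(r_1/\varphi)$ are $o(\epsilon)$, as is $E_1$. Moreover $\alpha$ is bounded there for $\bar s\ge1$. The corresponding statements hold for $\psi$. Since $\varphi_s=p\varphi$ and $\varphi_{ss}=p(\alpha+p)\varphi$, we obtain (\ref{asym}) where $s,\bar s\ge1$. On the two remaining tubes, the equation for $z$ and its counterpart at $\Gamma_2$ give smooth convergence to the cigars. So these metrics are asymptotic to the model as $\epsilon\to0$, and $g_Q$ satisfies (\ref{cone}).

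\paragraph{The rate of approach.}
For $g_Q$, put $Z=3y+u+v$ and $f=Z/\rho\ge0$. Add the rows of (\ref{system}), and use $\Box\rho=-H^2\rho=(2K_0-N)\rho$. This gives
\begin{equation}\label{f}
\Box f-2(H+y)f_s=(m-2K_0+2yH)f ,
\end{equation}
where at each point $m$ is a convex combination of $m_0,m_1,m_2$. Near either circle, $\Delta+2H\partial_s$ is the radial Laplacian of $\mathbb R^4$ plus a bounded drift. So the weak and strong maximum principles apply to (\ref{f}), including on the circles.

Suppose that $f$ vanished somewhere. Then $y=a=b=0$ at all earlier times, and $I=\alpha^2-N=\beta^2-N$ would be constant in space by (\ref{I}). Its values on $\Gamma_1$ and $\Gamma_2$ are then $2K_1$ and $2K_2$. These tend to $c_1^2\neq c_2^2$ as $t\to-\infty$, a contradiction. Hence $f>0$.

Now let the extinction time be $t=0$. By the exponential convergence to the round metric, $K_i=(1+O(|t|^\delta))/(4|t|)$, and the scale-invariant derivatives of the $K_i$ are $O(|t|^\delta)$. Recall that $p\le1/s$ and $q\le1/\bar s$, and that $k_2-1$ and $k_1-1$ vanish to second order on $\Gamma_1$ and $\Gamma_2$ respectively. So $m_j=(1+O(|t|^\delta))/|t|$, and the coefficient on the right of (\ref{f}) is $(1+O(|t|^\delta))/(2|t|)$. Applying the maximum principle to $\min f$ and $\max f$, we find
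\begin{equation}\label{Z}
C^{-1}|t|^{-1/2}\rho\le Z\le C|t|^{-1/2}\rho .
\end{equation}

For the lower bound on $\Pi$, write (\ref{uv}) as
\[
K_0Z=(3K_0+K_1+K_2)_s+K_0\big[(k_1^2-1)q-(k_2^2-1)p\big]
\]
and integrate over $L/3\le s\le2L/3$. On this interval $L$, $1/p$, $1/q$ and $\sqrt\rho$ are all comparable to $|t|^{1/2}$. By (\ref{Z}) the left side gives at least $C^{-1}$. The right side gives at most $C\Pi/|t|$. Hence $\Pi\ge C^{-1}|t|$.

For the upper bound, (\ref{cone}) and (\ref{Z}) show that the integrals of $y,u,v$ over $[0,L]$ are $O(|t|)$. They also show that $y_s$ and $u_s$ are bounded on $\Gamma_1$. By (\ref{acore}), on $\Gamma_1$,
\[
\partial_t(k_1-1)=-\frac{2+o(1)}{|t|}\,(k_1-1)+O(1),
\]
so $k_1-1=O(|t|)$ there. By (\ref{uv}),
\[
(k_1-1)_s=-(k_1+1)q\,(k_1-1)+u-k_1y .
\]
Since $q>0$, it follows that $k_1-1=O(|t|)$ everywhere. Starting from $\Gamma_2$ gives $k_2-1=O(|t|)$ in the same way. Finally, the oscillation of $\log K_0$ is $\int y\,ds=O(|t|)$. Thus $\Pi\le C|t|$, and (C) is proved.

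\section{Discussion}

We have shown that an ancient $U(1)\times U(1)$ invariant flow on $S^3$ with bounded orbits is determined by the flat torus in its UV limit, and that every flat torus occurs. Fateev's two parameters are the overall size of the torus and the angle between the two cycles that close off. The ratio $r_1/r_2$ of their lengths is a third parameter.

This parameter gives a geometric origin for the instability found in \cite{suneeta}. Among the diagonal solutions, any departure of $r_1/r_2$ from one changes the IR correction from order $\tau^3$ to order $\tau^2$. By continuity in $Q$, such solutions can be taken as close as we like to the sausage on any compact interval of RG time. The sausage is thus unstable, in the sense of rates, even within the class of ancient solutions with its own continuous symmetries. As usual, these statements concern the first-order flow, which describes the sigma model only while the curvature is small in string units.

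Some questions remain. We have not classified solutions with unbounded orbits, which include the pancake and the homogeneous solutions. Our proof of (C) uses the diagonal form of the metric, and we have not determined the rate when $Q_{12}\ne0$. We also do not know whether any of the sigma models with $r_1\ne r_2$ is integrable.

\section{Appendix: Useful formulae}

{\bf 1.} For the metric (\ref{form}), $\Delta=\partial_s^2+H\partial_s$ on invariant functions, and $H=\rho_s/\rho$. The Riccati equation says that $-(S_s+S^2)$ is the radial curvature operator. By the Gauss equation, the plane tangent to an orbit has curvature $-\det S$. Hence
\begin{equation}\label{aR}
\Ric(\partial_s,\partial_s)=-H_s-N,\qquad R=-2\rho_{ss}/\rho+2\det S .
\end{equation}
Since $[\partial_t,\partial_s]=\Ric(\partial_s,\partial_s)\,\partial_s$, every invariant function $f$ obeys
\begin{equation}\label{acomm}
\Box(f_s)=(\Box f)_s-Nf_s .
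\end{equation}

\medskip\noindent
{\bf 2.} The next equations are standard for flows with torus symmetry; see \cite{ls}. The Bochner formula for Killing fields gives $\Box G_{ij}=-2\langle\nabla X_i,\nabla X_j\rangle$. Componentwise, this reads
\begin{equation}\label{aG}
\Box G=-G_sG^{-1}G_s,\qquad\text{that is,}\qquad\tfrac12G^{-1}\partial_tG=S_s+HS=:J .
\end{equation}
Then $\partial_tS=J_s+2[S,J]+\Ric(\partial_s,\partial_s)S$, so $\Box S=2[S,S_s]-NS$. Both $S$ and $S_s$ are self-adjoint with respect to $G$, so $N_s^2\le4N\tr S_s^2$. Therefore
\begin{equation}\label{aN}
\Box N=-2\tr S_s^2-2N^2,\qquad\Box\sqrt N\le0\quad\text{where }N>0 .
\end{equation}

\medskip\noindent
{\bf 3.} For a diagonal metric, $\Box\log\varphi=\Box\log\psi=0$, $\Box p=-Np$ and $\Box q=-Nq$. Put $d=p^2-q^2$, so that $\alpha_s=d-a$ and $\beta_s=b-d$. We have
\begin{align*}
N_s&=2p^2\alpha+2q^2\beta,&N_{ss}&=2p^2(\alpha_s+2\alpha^2)+2q^2(\beta_s+2\beta^2),\\
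d_s&=2p^2\alpha-2q^2\beta,&\Box d&=-2Nd-2p^2\alpha^2+2q^2\beta^2 .
\end{align*}
Applying (\ref{acomm}) twice to $\Box\log p=\alpha^2-N$ gives
\begin{align*}
\Box\alpha&=2\alpha\alpha_s-N_s-N\alpha,\\
\Box\alpha_s&=2\alpha\alpha_{ss}+2\alpha_s^2-N_{ss}-N_s\alpha-2N\alpha_s .
\end{align*}
The same equations hold with $\beta$ in place of $\alpha$. Substituting $\alpha_s=d-a$ and $\beta_s=b-d$, we obtain
\begin{align}
\Box y&=-3Ny-2\alpha a+2\beta b,\nonumber\\
\Box a&=2\alpha a_s-2a^2-6q^2a+2q^2b+6q^2\beta y,\label{asys}\\
\Box b&=2\beta b_s+2b^2-6p^2b+2p^2a-6p^2\alpha y .\nonumber
\end{align}
Finally, $\Box(qu)=q(\Box u-Nu-2\beta u_s)$ and $\Box(pv)=p(\Box v-Nv-2\alpha v_s)$. Putting $a=qu$ and $b=pv$ in (\ref{asys}) gives (\ref{system}). Inserting (\ref{ab}) in its column sums gives (\ref{m}).

\medskip\noindent
{\bf 4.} From $K_1=-p_s-p^2$, $K_0=pq$ and (\ref{acomm}),
\[
\Box K_1=2K_1^2+2K_0K_2-2q^2(K_1-K_0),\qquad\Box\log K_0=2I+y(\beta-\alpha).
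\]
On $\Gamma_1$ we have $q=0$, $q_s=K_2=K_0$, $I=2K_1$ and $y(\beta-\alpha)=2y_s$. Also $\Delta=2\partial_s^2$ there on smooth invariant functions. By (\ref{uv}), $(K_1)_{ss}=K_0u_s-K_1^2+K_0^2$ on $\Gamma_1$. Hence $\partial_tK_1=4K_0^2+2K_0u_s$ and $\partial_t\log K_0=4K_1+4y_s$, so that
\begin{equation}\label{acore}
\partial_tk_1=-4K_0(k_1^2-1)+2u_s-4k_1y_s\qquad\text{on }\Gamma_1 .
\end{equation}

\begin{thebibliography}{99}
\bibitem{dhs} P. Daskalopoulos, R. Hamilton and N. Sesum, J. Diff. Geom. 91 (2012) 171, arXiv:0902.1158.
\bibitem{foz} V. A. Fateev, E. Onofri and Al. B. Zamolodchikov, Nucl. Phys. B406 (1993) 521.
\bibitem{bds} S. Brendle, P. Daskalopoulos and N. Sesum, Invent. Math. 226 (2021) 579, arXiv:2002.12240.
\bibitem{perelman} G. Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.
\bibitem{fateev} V. A. Fateev, Nucl. Phys. B473 (1996) 509.
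\bibitem{lukyanov} S. L. Lukyanov, Nucl. Phys. B865 (2012) 308, arXiv:1205.3201.
\bibitem{bkn} I. Bakas, S. Kong and L. Ni, J. Reine Angew. Math. 663 (2012) 209, arXiv:0906.0589.
\bibitem{bbll} T. Bourni, T. Buttsworth, R. Lafuente and M. Langford, \emph{Ancient Ricci flows of bounded girth}, arXiv:2302.04964.
\bibitem{suneeta} V. Suneeta, \emph{The sausage sigma model revisited}, arXiv:1409.4158.
\bibitem{ac} G. Anderson and B. Chow, Calc. Var. PDE 23 (2005) 1, arXiv:math/0211210.
\bibitem{brendle} S. Brendle, Acta Math. 225 (2020) 1.
\bibitem{bk} R. Bamler and B. Kleiner, Acta Math. 228 (2022) 1.
\bibitem{chen} B.-L. Chen, J. Diff. Geom. 82 (2009) 363.
\bibitem{h86} R. S. Hamilton, J. Diff. Geom. 24 (1986) 153.
\bibitem{h93} R. S. Hamilton, J. Diff. Geom. 37 (1993) 225.
\bibitem{shi} W.-X. Shi, J. Diff. Geom. 30 (1989) 223.
\bibitem{h82} R. S. Hamilton, J. Diff. Geom. 17 (1982) 255.
\bibitem{h95} R. S. Hamilton, Amer. J. Math. 117 (1995) 545.
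\bibitem{gm} D. Gromoll and W. Meyer, Ann. Math. 90 (1969) 75.
\bibitem{ds} P. Daskalopoulos and N. Sesum, \emph{Eternal solutions to the Ricci flow on $\mathbb R^2$}, Int. Math. Res. Not. (2006) 83610.
\bibitem{blt} T. Bourni, M. Langford and G. Tinaglia, J. Diff. Geom. 119 (2021) 187.
\bibitem{ls} J. Lott and N. Sesum, Comment. Math. Helv. 89 (2014) 1, arXiv:1102.4384.
\end{thebibliography}

\end{document}
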